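\documentclass{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{oldthm}{Theorem}
\renewcommand{\theoldthm}{\Alph{oldthm}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cC{\mathcal{C}}
\def\cN{\mathcal{N}}
\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}
\def\eps{\epsilon}
\def\la{\lambda}
\def\id{\mathrm{id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Robust renormalization for area-preserving maps]{Robust renormalization of bounded type for area-preserving maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

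\begin{abstract}
In the theory of period doubling, dissipative or conservative, a map is infinitely renormalizable only after a parameter has been tuned. We prove that area-preserving maps need no tuning if the combinatorics may vary in a finite set.

Every map in an open and dense subset of the smooth area-preserving maps with an elliptic periodic point is infinitely renormalizable of bounded type, with a priori bounds. It has an infinite binary tree of nested elliptic islands whose relative periods and scaling ratios are bounded by a universal constant. The open set contains an interval of H\'enon maps and all standard maps with small nonzero parameter.

As a consequence, each of these maps has at least $c\eps^{-\gamma}$ disjoint islands of area at least $\eps$, with a universal $\gamma>0$. The proof uses no computer estimates.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

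Renormalization describes the small scales of maps which lie on a stable manifold of a renormalization operator. Such maps are exceptional in all the classical settings. For quadratic-like maps the Feigenbaum--Coullet--Tresser class has codimension one \cite{Lyu1}, and the infinitely renormalizable real quadratic polynomials, of all combinatorial types together, have measure zero \cite{Lyu2}. The period-doubling class of strongly dissipative H\'enon-like maps also has codimension one \cite{dCLM}.

The conservative theory has been built on the same pattern. Eckmann, Koch and Wittwer gave a computer-assisted proof that the doubling operator has a hyperbolic area-preserving fixed point \cite{EKW}. Gaidashev and Johnson obtained a strong bound on the contraction in its stable manifold \cite{GJ}, and Gaidashev, Johnson and Martens used this bound to prove rigidity of the Cantor sets \cite{GJM}. These results concern a submanifold of positive codimension. As is pointed out in \cite{GJ}, a general understanding of conservative universality is lacking.

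Numerical experiments suggest that self-similar structure is much more common in conservative systems than this theory accounts for. At an arbitrarily chosen parameter one sees islands around islands on all accessible scales. Meiss studied this hierarchy by renormalization \cite{Mei}, and the Markov tree model of Meiss and Ott \cite{MO} is built on it. Power laws have been measured for the gaps in the chaotic region \cite{UF} and for the number of attractors created by weak damping \cite{RMG}.

The rigorous results on the hierarchy are statements about Baire category. A generic elliptic point is accumulated by other elliptic points and by homoclinic points \cite{Ze1}, and generic Hamiltonian systems have solenoids \cite{MM}. Elliptic islands accumulate on large hyperbolic sets for residual sets of parameters \cite{Du}. Generic maps in Newhouse domains, and generic maps with an elliptic point, are even universal \cite{GTS,GT}. In these arguments each new level of the hierarchy is created by a new perturbation, much smaller than the previous one. They give no bound on the periods or on the sizes of the islands, and they do not apply to all maps in an open set.

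The goal of this paper is the following result. A precise version is given in Section~\ref{results}.

\bigskip
\noindent{\bf Main Theorem.} {\it The maps which are infinitely renormalizable of bounded type, with a priori bounds and along all branches of a binary tree, contain an open and dense subset of the smooth area-preserving maps with an elliptic periodic point.}
\bigskip

The mechanism is a renormalization at a weakly split separatrix loop. If the saddle has a small exponent $h$, the return maps near the loop are close to standard maps, whose parameters run through a geometric progression with ratio $e^h$. Thus any desired parameter is available, up to a small error, without perturbing the map. This is the separatrix map of Chirikov \cite{Ch}; see \cite{Tr} for a rigorous treatment. Choosing a small parameter produces a new loop, and one would like to iterate. The use of overlapping branches to obtain an open property is in the spirit of the blenders of Bonatti and D\'{\i}az \cite{BD}.

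The obstacle is that the new splitting is exponentially small, while the return map differs from a standard map by a term of order $h$. The known lower bounds on the splitting \cite{Gel,GS,GB} are asymptotic statements about fixed families, and do not apply to it directly. We transfer them by a soft argument. The first Fourier coefficient of the splitting is holomorphic in the parameters, and an upper bound in the style of Fontich and Sim\'o \cite{FS} has almost the right exponent. A Cartan-type estimate then shows that the coefficient has almost the right size for most of the available branches. This is enough, because we are free to choose the branch.

\section{Renormalization for area-preserving maps}\label{prelim}

Area-preserving maps are assumed to preserve orientation. A holomorphic map is {\it real} if it commutes with complex conjugation, and {\it symplectic} if its Jacobian is $1$. A symplectic map $G$ of a domain in the cylinder $(\C/2\pi\Z)\times\C$ is {\it exact} if $G^*(y\,dx)-y\,dx$ is exact. Symplectic maps of convex planar domains are also counted as exact. A periodic point is {\it elliptic} if its multipliers are not real. Norms are supremum norms unless stated otherwise.

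We use the H\'enon family
$$H_a(x,u)=(1-ax^2-u,\;x)$$
and the family of cylinder maps
\begin{equation}\label{model}
S_{K,\la}:\qquad y'=y+K\sin x,\qquad x'=x+\la^{-1}\log(1+\la y').
\end{equation}
For $\la=0$ the second equation is $x'=x+y'$, and $S_K=S_{K,0}$ is the standard map. Put
$$K(h)=4\sinh^2(h/2).$$
The multipliers of $S_{K(h),\la}$ at the origin are $e^{\pm h}$. For $a>-1$ close to $-1$, the map $H_a$ has an elliptic fixed point and a saddle, both near $(1,1)$. The multipliers of the saddle are $e^{\pm h}$, where $\cosh h=1+\sqrt{1+a}$.

Let $B$ and $\hat B$ be the closed bidisks of radii $3$ and $20$ about $0\in\C^2$. Let $Q=[-2,2]^2$, and
$$A_R=\{(x,y)\in(\C/2\pi\Z)\times\C:\ |\Im x|\le R,\ |y|\le R\}.$$

\begin{definition}\label{cycle}
Let $F$ be a real symplectic map of a domain in $\C^2$ or in the cylinder. A {\it cycle} of period $q\ge2$ for $F$ is a real holomorphic embedding $\Psi$ of $\hat B$, with constant Jacobian, such that:
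\begin{itemize}
\item[$a)$] $F^j\circ\Psi$ is defined on $B$ for $0\le j\le q$, and $F^q\Psi(B)\subset\operatorname{int}\Psi(\hat B)$;
\item[$b)$] the sets $\Psi(\hat B)$ and $F^j\Psi(B)$ have diameter less than $1$;
\item[$c)$] the {\it pieces} $P_j=F^j\Psi(B\cap\R^2)$, $0\le j\le q$, are pairwise disjoint, except that $P_0$ may meet $P_q$.
\end{itemize}
The corresponding {\it renormalization} is $R_\Psi F=\Psi^{-1}\circ F^q\circ\Psi$, defined on $B$. Two cycles are {\it disjoint} if no piece of one meets a piece of the other.
\end{definition}

These conditions persist, with the same $\Psi$, under small perturbations of $F$.

We rely on three known results. The first is due to Gelfreich \cite{Gel} for the standard map. For the H\'enon map it is due to Gelfreich and Sauzin \cite{GS} and Gelfreich and Br\"annstr\"om \cite{GB}; see also \cite{BGM}. These papers prove asymptotic formulas, of which we need only the following consequence.

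\begin{oldthm}\label{split}
There is a constant $C$ such that, for all small $h>0$, the separatrices of the saddle with multipliers $e^{\pm h}$ cross at a primary homoclinic point at an angle at least $h^Ce^{-\pi^2/h}$ for the standard map, and at least $h^Ce^{-2\pi^2/h}$ for the H\'enon map.
\end{oldthm}

Here a primary homoclinic point is one whose orbit follows the separatrix loop once. The second result is the invariant curve theorem \cite{Mo2,He}, in two standard forms.

\begin{oldthm}\label{kam}
$i)$ A real exact symplectic map which is close enough to $S_0$ on $A_2$ has an analytic invariant graph in $|y+1|<1/4$. Its rotation number is of constant type, and the twist along it is nonzero, that is, the derivatives of the iterates are unbounded on it.

$ii)$ Let $\Gamma$ be an analytic invariant Jordan curve of an analytic area-preserving planar map, with rotation number of constant type and nonzero twist. Then every $C^5$-close area-preserving map has an invariant Jordan curve close to $\Gamma$.
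\end{oldthm}

The third result, due to Gelfreich and Turaev \cite{GT}, is used only for the density statement.

\begin{oldthm}\label{univ}
For a $C^\infty$-generic area-preserving surface diffeomorphism $F$ with an elliptic periodic point, the maps $\Psi^{-1}\circ F^q\circ\Psi$, where $q\ge1$ and $\Psi$ is an embedding with constant Jacobian, are $C^\infty$-dense among the area-preserving embeddings of a disk into $\R^2$.
\end{oldthm}

\section{Statement of main results}\label{results}

We write $w$ for a finite word in the letters $0,1$, and $|w|$ for its length.

\begin{definition}\label{tree}
An {\it island tree of type $L$} for an area-preserving map $f$ is a family of closed topological disks $D_w$ and integers $q_w$, with $q_\emptyset=1$, such that for some $C$, all $n\ge0$, all $|w|=n$ and $i=0,1$:
\begin{itemize}
\item[$a)$] $f^{q_w}(D_w)=D_w$, and the disks $f^j(D_w)$, $|w|=n$, $0\le j<q_w$, are pairwise disjoint;
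\item[$b)$] $q_{wi}/q_w$ is an integer between $2$ and $L$;
\item[$c)$] $D_w$ contains the $C^{-1}L^{-n}$-neighborhoods of $D_{w0}$, of $D_{w1}$, and of an elliptic periodic point of period $q_w$;
\item[$d)$] every disk $f^j(D_w)$ has diameter at most $C2^{-n}$.
\end{itemize}
\end{definition}

\begin{mainthm}
There are integers $r$ and $L$, a H\'enon map $H$, and a $C^r$-neighborhood $\cN$ of $H|_Q$ among area-preserving maps, with the following properties. Call an area-preserving $C^r$ surface diffeomorphism $F$ {\em captured} if $\Psi_\emptyset^{-1}\circ F^{q}\circ\Psi_\emptyset\in\cN$ for some $q\ge1$ and some smooth embedding $\Psi_\emptyset$ with constant Jacobian.
\begin{itemize}
\item[$i)$] {\em (Bounded type.)} If $F$ is captured, then $f=F^q$ has an island tree of type $L$.
\item[$ii)$] {\em (A priori bounds.)} There are charts $\Psi_w$ with $D_w\subset\Psi_w(Q)$ such that all renormalizations $\Psi_w^{-1}\circ f^{q_w}\circ\Psi_w$ lie in a fixed bounded $C^r$-neighborhood of $H|_Q$. The scalings $\Psi_w^{-1}\circ\Psi_{wi}$ belong to a fixed finite set.
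\item[$iii)$] {\em (Openness and density.)} The captured maps form a $C^r$-open set. On a closed surface, and for every integer $r'\ge r$ and for $r'=\infty$, they are dense among the area-preserving $C^{r'}$ diffeomorphisms with an elliptic periodic point.
\item[$iv)$] {\em (Examples.)} There is $\eps_0>0$ such that $H_a$ is captured for all $a\in(-1,-1+\eps_0)$, and $S_K$ is captured for all $K\in(0,\eps_0)$.
\end{itemize}
\end{mainthm}

\begin{cor}\label{cor}
There is a universal $\gamma>0$ such that the following holds for every captured map $F$, some $c=c(F)>0$ and all small $\eps>0$.
\begin{itemize}
\item[$i)$] The map $f=F^q$ has uncountably many Lyapunov stable minimal Cantor sets, on each of which it is an adding machine with relative periods at most $L$. Their union has Hausdorff dimension at least $\gamma$.
\item[$ii)$] $F$ has at least $c\eps^{-\gamma}$ pairwise disjoint periodic disks of area at least $\eps$, which surround points of distinct elliptic periodic orbits.
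\item[$iii)$] Every map $G$ which is $\eps$-close to $F$ in $C^1$ and satisfies $0<\det DG<1$ has at least $c\eps^{-\gamma}$ attracting periodic orbits.
\end{itemize}
\end{cor}

\begin{remark}
The sequence of scalings depends on $F$. We do not claim that a single combinatorial class has interior, and we prove neither convergence of renormalizations nor rigidity. The constants $r$, $L$ and $\gamma$ are not computed. Deep islands are enclosed by the invariant curves of the earlier levels, so the theorem says nothing about transport from a given chaotic region.
\end{remark}

\section{Coordinate changes near a separatrix loop}\label{coords}

A {\it loop} consists of the following data. First, $X$ is a real holomorphic Hamiltonian vector field with a saddle whose eigenvalues are $\pm1$. Second, $z_0(s)$ is a real homoclinic solution, holomorphic near
$$W=\{s\in\C:\ |\Im s|\le\beta+|\Re s|/4\},$$
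which tends to the saddle as $s\to\infty$ in $W$. Third, $V$ is a bounded neighborhood of the closure of $z_0(W)$.

A symplectic map $G$ on $V$ is {\it $(h,\delta)$-close} to the loop if
$$0<|h|\le\delta,\qquad |\arg h|\le1/5,\qquad \|G-\id-hX\|_V\le\delta|h|.$$
The number $h$ may be complex. In this section and the next, $o(1)$ refers to $\delta\to0$, and constants do not depend on $G$ or $h$. There are two examples.

\smallskip
\noindent{\it The pendulum.} Here $X=(p,\sin x)$ on the cylinder, $z_0=(4\arctan e^s,\,2/\cosh s)$, and $\beta<\pi/2$ is arbitrary. In the coordinates $(x,p)=(x,y/h)$ we have $S_{K(h),\la}=\id+hX+O(h^2)$, uniformly for $|\la|\le1$.

\smallskip
\noindent{\it The cubic loop.} Here $X=(p,w-w^2)$, the first component of $z_0$ is $\frac32\cosh^{-2}(s/2)$, and $\beta<\pi$ is arbitrary. Let $(x_*,x_*)$ be the saddle of $H_a$. The substitution $x_n=x_*+K(h)w_n/a$ turns $x_{n+1}+x_{n-1}=1-ax_n^2$ into
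$$w_{n+1}-2w_n+w_{n-1}=K(h)(w_n-w_n^2).$$
With $p_n=(w_n-w_{n-1})/h$ this gives $H_a=\id+hX+O(h^2)$.

\smallskip
An $(h,\delta)$-close map has a saddle with multipliers $e^{\pm\mu}$, where $\mu=h(1+o(1))$. As $s\to\mp\infty$, the solution $z_0(s)$ differs from the saddle of $X$ by $e^{\pm s}e_\pm$ plus higher order terms. We normalize the eigenvectors of $G$ to have the same first components as $e_\pm$, and use them as a basis for affine coordinates $(u,v)$ centered at the saddle of $G$. Put $I=uv$.

The next lemma is Moser's normal form \cite{Mo1}, in a uniform version like that of \cite{FS}. We include a proof because we need complex parameters.

\begin{lemma}\label{nf}
For small $\delta$ there are a map $\chi=\id+O(|u|^2+|v|^2)$ on a fixed bidisk and a function $\vartheta(I)=\mu(1+O(I))$ such that
$$G\circ\chi=\chi\circ N,\qquad N(u,v)=(e^{\vartheta(I)}u,\ e^{-\vartheta(I)}v).$$
The Jacobian of $\chi$ is a function $J(I)$. These objects depend continuously on $G$ and holomorphically on parameters, and they are real if $G$ and $h$ are.
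\end{lemma}

\begin{proof}
Write $G=(e^\mu u+hf,\ e^{-\mu}v+hg)$, where $f$ and $g$ are uniformly $O(|u|^2+|v|^2)$. Expand a function on the bidisk of radius $\varrho$ as
$$\phi=\sum_{k\ge0}\phi_k(I)u^k+\sum_{k<0}\phi_k(I)v^{-k}.$$
The norm $\|\phi\|=\sum_k\varrho^{|k|}\sup_{|I|\le\varrho^2}|\phi_k|$ is submultiplicative. Composition with $N$ multiplies $\phi_k$ by $e^{k\vartheta}$.

We look for $\chi=(u+\phi,v+\tilde\phi)$ and $\vartheta=\mu+h\omega(I)$, where $\phi$ and $\tilde\phi$ vanish to second order, $\phi_1=\tilde\phi_{-1}=0$ and $\omega(0)=0$. We impose
$$e^{\vartheta}=e^\mu+h(f\circ\chi)_1,\qquad
\phi_k=\frac{h(f\circ\chi)_k}{e^{k\vartheta}-e^{\mu}}\ \ (k\ne1),\qquad
\tilde\phi_k=\frac{h(g\circ\chi)_k}{e^{k\vartheta}-e^{-\mu}}\ \ (k\ne-1).$$
Suppose $\|\phi\|,\|\tilde\phi\|<\varrho$ and $|\omega|<1/100$. For $k\ne\pm1$ respectively, $k\vartheta\mp\mu$ has modulus at least $|h|/2$ and makes an angle less than $\pi/4$ with the real axis. Hence the denominators are at least $|h|/C$ in modulus. The right-hand sides therefore define new $\phi,\tilde\phi$ of norm $O(\varrho^2)$ and a new $\omega$ of norm $O(\varrho)$. For a small fixed $\varrho$ this is a holomorphic map of a ball strictly into itself. By the Earle--Hamilton theorem \cite{EH} it has a unique fixed point, which is the limit of its iterates. This gives the statements about dependence and reality.

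Only one component of the conjugacy equation has been omitted, so
$$G\circ\chi=\chi\circ N-(0,\nu(I)v),\qquad \nu(0)=0.$$
Suppose that $\nu=cI^j+\dots$ with $c\ne0$. Both $G$ and $N$ have Jacobian $1$. Taking Jacobians, with $J=\det D\chi$, we find
$$J\circ N-J=c(j+1)e^\mu I^j+\text{terms of degree}>2j.$$
This is impossible, since $(J\circ N-J)_0=0$. So $\nu=0$. Then $J\circ N=J$, and $J$ depends only on $I$.
\end{proof}

Define an energy $E=\mu^{-1}\int_0^I\vartheta J\,dI=I+O(I^2)$, and two time-energy charts
$$\Phi^u(t,E)=\chi(e^{\vartheta t},Ie^{-\vartheta t}),\qquad \Phi^s(t,E)=\chi(Ie^{\vartheta t},e^{-\vartheta t}).$$
Both pull the area form back to the same constant multiple of $dt\wedge dE$. Both satisfy
\begin{equation}\label{shift}
G\circ\Phi(t,E)=\Phi(t+1,E),
\end{equation}
and we use this equation to continue $\Phi^u$ forward and $\Phi^s$ backward. Near the saddle they are related by
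\begin{equation}\label{passage}
\Phi^s(t,E)=\Phi^u\bigl(t+\vartheta(I)^{-1}\log I,\ E\bigr).
\end{equation}

\begin{lemma}\label{box}
There are $\eps_1,C>0$ such that the following holds for small $\delta$.
\begin{itemize}
\item[$i)$] The maps $(s,E)\mapsto\Phi^{u,s}(s/h,E)$ embed the box $|s|,|E|\le\eps_1$, and their derivatives and inverse derivatives there are bounded by $C$. For real $h$, bounded real $s$ and $E=o(1)$ their values are $z_0(s)+o(1)$.
\item[$ii)$] The transition map $\Theta=(\Phi^s)^{-1}\circ\Phi^u$ has the form
$$\Theta(t,E)=(t+\alpha(t,E),\ E+\rho(t,E)).$$
The functions $\alpha$ and $\rho$ are $1$-periodic in $t$, holomorphic for $|\Im t|\le\beta\Re(1/h)$ and $|E|\le\eps_1$, and satisfy $|h\alpha|,|\rho|\le C$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider any sequence of maps with $\delta\to0$. After passing to a subsequence, $\arg h$, $\chi$ and $\vartheta/h$ converge. Dividing the conjugacy equation by $h$ shows that the limit of $\chi$ puts $X$ in normal form.

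Let $s$ be real, or close to the segment $[-i\beta,i\beta]$. The rays $s\mp h\R_+$ stay close to $W$, because $\tan(1/5)<1/4$. Thus $\Phi^{u,s}(s/h,E)$ is obtained from the local chart by $O(1/|h|)$ steps of an Euler scheme for $X$ along one of these rays. For small $E$ the scheme converges uniformly. The limits $\Phi_0^{u,s}(s,E)$ solve $\partial_s\Phi_0=X\circ\Phi_0$ and have a constant nonzero Jacobian. By our normalization, $\Phi_0^{u,s}(s,0)=z_0(s)$. The possible limits form a compact family, and $i)$ follows.

It also follows that $(\Phi_0^s)^{-1}\circ\Phi_0^u$ has a branch near $[-i\beta,i\beta]\times\{0\}$ which is the identity on $E=0$. Hence, in the variable $s=ht$, the map $\Theta$ is defined and bounded on a fixed neighborhood of this set. By (\ref{shift}) it commutes with $t\mapsto t+1$. The integer translates of the neighborhood cover the strip in $ii)$.
\end{proof}

The {\it splitting function} of $G$ is
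$$\sigma(t)=\rho(t,0)=\sum_{j\in\Z}\sigma_je^{2\pi ijt}.$$
Its coefficients depend continuously on $G$ and holomorphically on parameters. By Lemma~\ref{box},
\begin{equation}\label{upper}
|\sigma_j|\le Ce^{-2\pi\beta|j|\Re(1/h)}.
\end{equation}
The same bound holds for the Fourier coefficients of $\rho(\cdot,E)$ and $h\alpha(\cdot,E)$.

In the chart $\Phi^s$ the stable separatrix is $E=0$, and the unstable one is the curve $(t+\alpha(t,0),\sigma(t))$. Primary homoclinic orbits correspond to real zeros of $\sigma$. The charts distort angles by at most a power of $h$. So Theorem~\ref{split} bounds $\sup_\R|\sigma'|$ from below. If $\beta$ is close to its limiting value, the harmonics with $|j|\ge2$ are negligible by (\ref{upper}). We conclude that, for small $h>0$,
\begin{equation}\label{lower}
|\sigma_1(S_{K(h)})|\ge h^{C}e^{-\pi^2/h},\qquad |\sigma_1(H_a)|\ge h^{C}e^{-2\pi^2/h}.
\end{equation}

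\section{The separatrix renormalization}\label{sep}

\begin{prop}\label{return}
Fix a loop with $2\pi\beta\ge9$, and $R\ge2$. The following holds for small $\delta$. Let $h>0$, and let $G$ be real, exact and $(h,\delta)$-close to the loop. Suppose that
\begin{equation}\label{hyp}
|\sigma_1(G)|\ge e^{-(2\pi\beta+1)/h}.
\end{equation}
Put $\la=\mu/2\pi$. Then there is a progression $K_m=K_0e^{\mu m}$, $m\in\Z$, $K_0>0$, with the following property. Whenever $h^3\le K_m\le R$, there are a real embedding $\psi$ with constant Jacobian and a real exact symplectic map $G_m$ on $A_R$ such that
\begin{equation}\label{conj}
G\circ\psi(x,y)=\psi(x+2\pi,y),\qquad G^m\circ\psi=\psi\circ\tilde G_m,
\end{equation}
where $\tilde G_m$ is a lift of $G_m$, and
\begin{equation}\label{error}
\|G_m-S_{K_m,\la}\|_{A_R}\le e^{-5/h}.
\end{equation}
The chart $\psi$ is defined on any prescribed bounded subset of $\C^2$, if $\delta$ is small enough. The objects $K_m$, $\psi$ and $G_m$ depend continuously on $G$.
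\end{prop}

\begin{proof}
Put $\theta=e^{-2\pi\beta/h}$. We write $O^*(\cdot)$ for a bound which holds up to a fixed power of $h$. All estimates are for bounded $|\Im t|$.

\smallskip
\noindent{\it Step 1).} Let $\alpha_0=O(1/h)$ be the mean of $\alpha(\cdot,0)$. By (\ref{upper}) and Cauchy estimates,
$$\alpha=\alpha_0+O^*(\theta+|E|),\qquad \partial_t\alpha,\ \partial_t\rho=O^*(\theta).$$
Since $\Theta$ is symplectic, $(1+\partial_t\alpha)(1+\partial_E\rho)-\partial_E\alpha\,\partial_t\rho=1$. Hence $\partial_E\rho=O^*(\theta)$, and
$$\rho(t,E)=\sigma(t)+O^*(\theta|E|).$$

Consider the closed curve which follows the unstable separatrix from the saddle to $\Phi^u(0,0)$, crosses to the stable separatrix along a line $t=\mathrm{const}$ of the chart $\Phi^s$, and returns to the saddle. Since $G$ is exact, this curve and its image have the same action. Their difference bounds the region between the two separatrices over one period. So the signed area of that region vanishes:
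\begin{equation}\label{flux}
\int_0^1\sigma(t)\,(1+\partial_t\alpha(t,0))\,dt=0.
\end{equation}
This says that $\Theta$ is exact on the cylinder $t\in\C/\Z$. It also gives $\sigma_0=O^*(\theta^2)$. Therefore, for some real $x_0\in[0,2\pi)$,
$$\sigma(t)=2|\sigma_1|\sin(2\pi t-x_0)+O^*(\theta^2).$$

\smallskip
\noindent{\it Step 2).} Define
$$E_m=e^{-\mu(m+\alpha_0)},\qquad K_m=\frac{2|\sigma_1|}{\la E_m},\qquad \psi(x,y)=\Phi^u\Bigl(\frac{x+x_0}{2\pi},\ E_m(1+\la y)\Bigr).$$
If $K_m\ge h^3$, then $E_m=O^*(\theta)$, and so $m\ge 1/h^2$. The first equation in (\ref{conj}) is (\ref{shift}).

Write $E'=E+\rho(t,E)$, and let $I'$ correspond to $E'$. We pass to the chart $\Phi^s$, iterate until the orbit is near the saddle, apply (\ref{passage}), and continue in the chart $\Phi^u$. The result is
\begin{equation}\label{ret}
G^m\circ\Phi^u(t,E)=\Phi^u\bigl(t+\alpha(t,E)+\vartheta(I')^{-1}\log I'+m,\ E'\bigr).
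\end{equation}
This formula defines $\tilde G_m$ in the coordinates $(x,y)$. It is the composition of $\Theta$ with a shear, so $G_m$ is real and exact symplectic. By Step 1,
$$y'=y+\frac{\rho}{\la E_m}=y+K_m\sin x+O^*(\theta)+O^*\Bigl(\frac{\theta^2}{|\sigma_1|}\Bigr).$$
Next, $\vartheta(I')^{-1}\log I'=\mu^{-1}\log E'+O^*(\theta)$, and $\mu^{-1}\log E_m=-m-\alpha_0$. Hence
$$x'=x+\la^{-1}\log(1+\la y')+O^*(\theta).$$
By (\ref{hyp}), all errors are $O^*(\theta e^{1/h})=O^*(e^{-8/h})$. This proves (\ref{error}).
\end{proof}

We record what the orbits in (\ref{ret}) look like. Let $z$ range over a bounded subset of the lift of $A_R$, and let $0\le d\le m+O(1)$. The point $G^d\psi(z)$ is $o(1)$-close to $z_0(hd)$ for $d\le m/2$, and to $z_0(h(d-m))$ for $d\ge m/2$. Thus the orbit follows the real loop exactly once.

Suppose now that $z$ and $z'$ are real and $G^d\psi(z)=\psi(z')$. The loop passes through $z_0(0)$ only once, so $hd=o(1)$ or $h(d-m)=o(1)$. Since $\Phi^u$ is injective on the box of Lemma~\ref{box}, it follows that
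\begin{equation}\label{first}
z'=z+(2\pi d,0)\qquad\text{or}\qquad z'=\tilde G_m(z)+(2\pi(d-m),0).
\end{equation}
In other words, $G_m$ is the first return map to a fundamental domain of $G$.

\begin{lemma}\label{transfer}
Every cycle of $G_m$ in $A_R$ induces a cycle of $G$ with the same renormalization. Disjoint cycles induce disjoint cycles. All iterates of an induced cycle lie $o(1)$-close to the real loop.
\end{lemma}

\begin{proof}
Let $\Psi'$ be a cycle of period $q'$ for $G_m$, with pieces $P_k$. By Definition~\ref{cycle}$\,b)$ we can lift $\Psi'$ and the maps $G_m^k\circ\Psi'$ to the region $|\Re x|\le2\pi+1$. We choose the lift $\tilde P_{q'}$ inside $\tilde\Psi'(\hat B)$. Then $\tilde G_m(\tilde P_k)=\tilde P_{k+1}+(2\pi j_k,0)$ with bounded integers $j_k$. With $n_k=m-j_k$ we get $G^{n_k}\psi(\tilde P_k)=\psi(\tilde P_{k+1})$, and the same relation holds for the complex iterates.

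Put $\Psi=\psi\circ\tilde\Psi'$ and $q=\sum n_k$. Then $\Psi^{-1}\circ G^q\circ\Psi=R_{\Psi'}G_m$. The iterates have diameter $o(1)$ and lie near the loop. The pieces are the sets $G^i\psi(\tilde P_k)$ with $k<q'$ and $0\le i<n_k$, together with $\psi(\tilde P_{q'})$.

Suppose that $G^i\psi(z)=G^j\psi(z')$, where $z\in\tilde P_k$, $z'\in\tilde P_l$ and $d=i-j\ge0$. The map $G$ is $C^1$-close to the identity near the loop, hence injective there. So (\ref{first}) applies.

In the first case of (\ref{first}), $P_k$ meets $P_l$. Then $k=l$ or $\{k,l\}=\{0,q'\}$. The two lifts lie in one set of diameter less than $1$, so $d=0$. This is the only kind of intersection that Definition~\ref{cycle} allows. In the second case, $P_{k+1}$ meets $P_l$, and the same argument gives $d=n_k$. This contradicts $d<n_k$. If $z$ and $z'$ come from two disjoint cycles, then neither case can occur.
\end{proof}

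\section{Lower bounds on the splitting. An invariant class}\label{class}

The return map $G_m$ is exponentially close to $S_{K,\la}$. However, $\la$ is of order $h$, which is far larger than the splitting we have to detect. The following discrete version of Cartan's estimate overcomes this.

\begin{lemma}\label{cartan}
There is an absolute constant $C_0\ge1$ with the following property. Let $g$ be holomorphic on the disk $|z-c|\le4\varrho$, where $c\in\R$. Suppose that $|g|\le e^M$ and $|g(c)|\ge e^{-M}$, with $M\ge1$. Let $Z\subset[c-\varrho,c+\varrho]$ consist of $N\ge C_0M$ points at mutual distances at least $\varrho/(1000N)$. Then $|g|>e^{-C_0M}$ on at least three quarters of $Z$.
\end{lemma}

\begin{proof}
By Jensen's formula, $g$ has $n\le7M$ zeros $a_j$ in $|z-c|\le3\varrho$. The function $g_1=g/\prod_j\bigl((z-a_j)/3\varrho\bigr)$ has no zeros there. It satisfies $|g_1|\le3^ne^M$ by the maximum principle, and $|g_1(c)|\ge e^{-M}$. Harnack's inequality gives $\log|g_1|\ge-11M$ for $|z-c|\le\varrho$. So
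$$\log|g(z)|\ge-11M-\sum_j\log^+\frac{3\varrho}{|z-a_j|},\qquad z\in Z.$$
For each $j$, discard the nearest point of $Z$ on each side of $\Re a_j$. This removes at most $14M\le N/8$ points. Put $d=\varrho/(1000N)$. The sum of the $j$-th term over the remaining points is at most
$$2\sum_{k\ge1}\log^+\frac{3\varrho}{kd}\le\frac{6\varrho}{d}=6000N.$$
By Markov's inequality, the sum over $j$ exceeds $48000\,n$ at no more than $N/8$ of the remaining points. We may take $C_0=10^6$.
\end{proof}

We now fix
$$\eta=\frac1{120\,C_0^2},\qquad \eta_1=2C_0\eta,$$
and the pendulum loop with $2\pi\beta=\pi^2-\eta$. We fix $R\ge3$ so large that $V$ lies in $\{|\Im x|\le R-2,\ |p|\le R\}$. Put $h_k=2^{-k}$, $J_k=[h_k,\tfrac{25}{24}h_k]$, and
$$\Sigma(h,\la)=e^{\pi^2/h}\,\sigma_1(S_{K(h),\la}).$$
For large $k$ this function is holomorphic on $|h-h_k|\le h_k/6$, $|\la|\le1$. By (\ref{upper}) and (\ref{lower}),
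\begin{equation}\label{Sigma}
|\Sigma|\le e^{2\eta/h_k}\ \text{ on this set},\qquad |\Sigma(h,0)|\ge e^{-\eta/h}\ \text{ for }h\in J_k.
\end{equation}
Define the open sets
$$\Lambda_k=\{\la\in(-1,1):\ |\Sigma(h_k,\la)|>e^{-\eta_1/h_k}\}.$$

\begin{definition}\label{Ck}
The class $\cC_k$ consists of the real exact symplectic maps $G$ on $A_R$ for which there are $h\in J_k$ and $\la\in[-h,h]$ with
$$\|G-S_{K(h),\la}\|_{A_R}\le e^{-1/h},\qquad |\sigma_1(S_{K(h),\la})|\ge e^{-10/h},\qquad \frac h{2\pi}\in\Lambda_{k+1}.$$
\end{definition}

The second condition allows us to renormalize $G$. The third looks one step ahead, since $h/2\pi$ is essentially the value of $\la$ after renormalization.

\begin{prop}\label{descent}
Let $k$ be large and $G\in\cC_k$. Then $G$ satisfies the hypotheses of Proposition~\ref{return}, and $G_m\in\cC_{k+1}$ for some $m$.
\end{prop}

\begin{proof}
{\it Step 1).} Write $S=S_{K(h),\la}$. The symplectic map $S^{-1}\circ G$ is $O(e^{-1/h})$-close to the identity. Multiply its generating function by a complex number $\zeta$, and compose the resulting map with $S$. This gives a holomorphic family of symplectic maps $G_\zeta$, $|\zeta|\le h^3e^{1/h}$, with $G_0=S$ and $G_1=G$. In the coordinates $(x,y/h)$ each of them equals $\id+hX+O(h^2)$ on $V$. By (\ref{upper}) and the Schwarz lemma,
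$$|\sigma_1(G)-\sigma_1(S)|\le Ch^{-3}e^{-(\pi^2-\eta+1)/h},\qquad |\mu-h|\le Ch^{-2}e^{-1/h}.$$
Since $\pi^2-\eta+1>10.8$, we get $|\sigma_1(G)|\ge\frac12e^{-10/h}$. This implies (\ref{hyp}).

Put $\la'=\mu/2\pi$. It differs from $h/2\pi\in\Lambda_{k+1}$ by $O(h^{-2}e^{-1/h})$. By (\ref{Sigma}) and a Cauchy estimate,
\begin{equation}\label{anchor}
|\Sigma(h_{k+1},\la')|\ge e^{-2\eta_1/h_{k+1}}.
\end{equation}

\smallskip
\noindent{\it Step 2).} Let $Z$ be the set of $h'\in J_{k+1}$ such that $K(h')=K_m$ for some $m$. The distance between consecutive points of $Z$ is $\frac12h'\mu(1+o(1))$. It lies between $0.9\,h_{k+1}^2$ and $1.1\,h_{k+1}^2$. So $Z$ has $N\ge1/(30h_{k+1})$ points.

Apply Lemma~\ref{cartan} to $\Sigma(\cdot,\la')$ and $Z$, with $c=h_{k+1}$, $\varrho=h_{k+1}/24$ and $M=2\eta_1/h_{k+1}$. Its hypotheses follow from (\ref{Sigma}), (\ref{anchor}) and $C_0M=1/(30h_{k+1})$. For three quarters of the points $h'\in Z$ we obtain
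$$|\sigma_1(S_{K(h'),\la'})|\ge e^{-\pi^2/h'-1/(30h_{k+1})}\ge e^{-10/h'}.$$

Apply the lemma again, to $\Sigma(h_{k+2},\cdot)$ and $Z/2\pi$, with $c=0$, $\varrho=h_{k+1}$ and $M=2\eta/h_{k+2}$. This time the lower bound at the center is given by (\ref{Sigma}), and $C_0M=\eta_1/h_{k+2}\le N$. For three quarters of the points $h'\in Z$ we obtain $h'/2\pi\in\Lambda_{k+2}$.

Choose $h'$ with both properties, and the corresponding $m$. Then $|\la'|\le h'$, and the error $e^{-5/h}$ in (\ref{error}) is smaller than $e^{-1/h'}$. So $G_m\in\cC_{k+1}$.
\end{proof}

\begin{lemma}\label{entry}
Fix a large $k$. Let $F=S_K$ with $K>0$ small enough, or $F=H_a$ with $a+1>0$ small enough. Then there is $m$ such that the return map $F_m$ of Proposition~\ref{return} belongs to $\cC_k$. The same holds, with the same $m$, for all real exact symplectic maps close enough to $F$.
\end{lemma}

\begin{proof}
For $H_a$ we use the cubic loop with $2\pi\beta=2\pi^2-\frac12$. In both cases (\ref{hyp}) follows from (\ref{lower}), and it is an open condition.

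Apply Lemma~\ref{cartan} to $\Sigma(h_{k+1},\cdot)$ as above, with any equally spaced set of at least $1/(30h_k)$ points in $J_k/2\pi$. It shows that $J_k$ contains an open interval $J$ with $J/2\pi\subset\Lambda_{k+1}$. If the exponent $\mu$ of $F$ is small enough, the progression $K_m$ meets $K(J)$, say at $K(h')$. By (\ref{error}), $F_m$ is $O(\mu)$-close to $S_{K(h'),0}$. For small $\mu$ all the conditions of Definition~\ref{Ck} hold with $h'$ and $\la=0$, and they persist under small changes of $F$.
\end{proof}

\section{Return to the H\'enon family}\label{henon}

The renormalizations considered so far act on cylinders. To obtain periodic disks we return to the H\'enon family.

\begin{lemma}\label{window}
For every $a\in(-1,0)$ and $\delta'>0$ there is $K>0$ such that $S_K$ has two disjoint cycles of period $3$ whose renormalizations are within $\delta'$ of $H_a$ on $B$.
\end{lemma}

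\begin{proof}
Orbits of $S_K$ are sequences with
$$x_{n+1}-2x_n+x_{n-1}=K\sin x_n,\qquad y_n=x_n-x_{n-1}.$$
Let $b=2\pi N-\pi/6$ with $N$ a large integer, and $K_*=2b-\pi$. The $3$-periodic sequence $\pi/2,b,b$ is an orbit for $K=K_*$. Take $|K-K_*|\le1$.

Given complex $x_0=u$ and $x_3=u'$ within distance $1$ of $\pi/2$, the equations at $n=1,2$ have a unique solution near $(b,b)$. By symmetry it has the form $x_1=Y(u,u')$, $x_2=Y(u',u)$, and $Y=b+O(1/K)$. Implicit differentiation gives
$$\partial_2Y=\frac1{(2+K\cos x_1)(2+K\cos x_2)-1}=\frac{4+o(1)}{3K^2}.$$
The sequence $u_n=x_{3n}$ satisfies
$$Y(u_n,u_{n+1})+Y(u_n,u_{n-1})-2u_n-K\sin u_n=0.$$

Choose $u_*=\pi/2+O(1/K)$ with $K\cos u_*=2\partial_1Y(u_*,u_*)-2$. Let $Y_*$, $Y_1$ and $c$ be the values of $Y$, $\partial_1Y$ and $\partial_2Y$ at $(u_*,u_*)$. For $\xi_n=u_n-u_*$ the recurrence becomes
$$c(\xi_{n+1}+\xi_{n-1})+g(K)+\tfrac12K\sin u_*\;\xi_n^2=O\bigl(K|\xi|^3+K^{-1}|\xi|^2\bigr),$$
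where $g(K)=2Y_*-2u_*-K\sin u_*=K_*-K+O(1/K)$. Put $\tau=2ac/(K\sin u_*)$, which is of order $K^{-3}$. By the intermediate value theorem we can choose $K$ with $g(K)=-c\tau$. Then $\zeta_n=\xi_n/\tau$ satisfies
$$\zeta_{n+1}=1-a\zeta_n^2-\zeta_{n-1}+O(K^{-2})$$
on bounded sets. Define the affine chart
$$\Psi(\zeta,\zeta')=\bigl(u_*+\tau\zeta,\ \ u_*-Y_*+(1-Y_1)\tau\zeta-c\tau\zeta'\bigr).$$
Since $y_{3n}=u_n-Y(u_n,u_{n-1})$, we have $\Psi^{-1}(x_{3n},y_{3n})=(\zeta_n,\zeta_{n-1})+O(K^{-2})$. Hence $\Psi^{-1}\circ S_K^3\circ\Psi=H_a+O(K^{-2})$ on $B$.

The iterates have diameter $O(1/K)$. On the cylinder they lie near the points $(\pi/2,-K_*/2)$, $(-\pi/6,K_*/2)$ and $(-\pi/6,0)$. So $\Psi$ is a cycle. As $S_K$ is odd, $-\Psi$ is a second cycle, disjoint from the first.
\end{proof}

\begin{prop}\label{back}
Let $k$ be large, $G\in\cC_k$, $a\in(-1,0)$ and $\delta'>0$. Then $G$ has two disjoint cycles, contained in $|y|\le1/2$, whose renormalizations are within $\delta'$ of $H_a$ on $B$.
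\end{prop}

\begin{proof}
Take $K$ from Lemma~\ref{window}, applied with $\delta'/2$. For some $R'>2K$, the two cycles persist for all real symplectic maps close to $S_K$ on $A_{R'}$.

Apply Proposition~\ref{descent} repeatedly, until we reach a map in $\cC_l$ with $l$ very large. To this map apply Proposition~\ref{return}, with $R'$ in place of $R$. We can choose $m$ with $K_m/K=1+O(h_l)$, and we have $\la=O(h_l)$. So this last return map is as close to $S_K$ as we wish, and it has the two cycles. Lemma~\ref{transfer} carries them back to $G$, one step at a time. They end up near the loop of $G$, where $|y|=O(h_k)$.
\end{proof}

We now fix $k$ so large that Proposition~\ref{back} applies and that Theorem~\ref{kam}$\,i)$ applies to all maps in $\cC_k$. We also fix $H=H_a$, with $a$ close to $-1$ as in Lemma~\ref{entry}. Let $\psi$ be the chart and $H_m^{\mathrm{ret}}\in\cC_k$ the return map that the lemma provides for $H$.

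Take the invariant graph of $H_m^{\mathrm{ret}}$ in $|y+1|<1/4$, and the image under $\psi$ of one period of its lift. By (\ref{conj}), the successive $H$-images of this arc join end to end. They follow the loop once and come back to the image of the lifted graph. By (\ref{first}) they form an analytic invariant Jordan curve $\Gamma$ close to the loop. If the lifted graph has rotation number $\omega$, then $\Gamma$ has rotation number $\pm1/(m-\omega)$, which is again of constant type. The twist along $\Gamma$ is nonzero, since it is nonzero for the return map. So Theorem~\ref{kam}$\,ii)$ applies to $\Gamma$.

The interior of $\Gamma$ is invariant and contains the elliptic fixed point of $H$. The inside of the cubic loop is the side of positive $E$, so the interior of $\Gamma$ lies on the side of larger $y$. Hence we can choose a compact set $D_*$ in the interior of $\Gamma$ which contains a neighborhood of the elliptic point, and a neighborhood of all the points $H^d\psi(x,y)$ with $(x,y)$ real, $|x|\le2\pi+1$, $|y|\le1/2$ and $0\le d\le2m$. We have obtained the following property.

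\medskip
\noindent$(*)$\quad {\it Every area-preserving map $F$ which is $C^5$-close to $H$ on $Q$ has an invariant closed disk $D(F)\subset Q$. This disk contains a fixed neighborhood of $D_*$, and $F$ has an elliptic fixed point in $D_*$.}
\medskip

Let $\cU_\delta$ be the set of real symplectic maps $F$ on $\operatorname{int}B$ with $\|F-H\|\le\delta$. We fix $\delta>0$ so small that Lemma~\ref{entry} applies to every $F\in\cU_{2\delta}$, that $(*)$ applies to a $C^5$-neighborhood of $\cU_\delta$, and that the corresponding points $F^d\psi(x,y)$, formed with the chart of $F$, lie in the interior of $D_*$.

\begin{prop}\label{analytic}
There is a finite set of pairs $(\Psi,q)$ with the following property. Every $F\in\cU_\delta$ has two disjoint cycles in this set such that:
\begin{itemize}
\item[$i)$] $R_\Psi F\in\cU_{\delta/2}$;
\item[$ii)$] $\Psi(\hat B)$ and the sets $F^j\Psi(B)$ lie in $\frac12B$, and the pieces lie in the interior of $D_*$.
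\end{itemize}
The distances between disjoint pieces are bounded below independently of $F$.
\end{prop}

\begin{proof}
Let $F\in\cU_\delta$. Lemma~\ref{entry}, Proposition~\ref{back} and Lemma~\ref{transfer} give two disjoint cycles with renormalizations in $\cU_{\delta/4}$. They lie near the loop of $H$, which is close to $(1,1)$. Their pieces lie in the interior of $D_*$ by the choice of $\delta$. The same two cycles satisfy $i)$ and $ii)$, with a uniform separation of pieces, for all maps close enough to $F$ on $\frac23B$. By Montel's theorem $\cU_\delta$ is compact for uniform convergence on $\frac23B$, so finitely many such neighborhoods cover it.
\end{proof}

\section{Finite smoothness. Proof of Main Theorem}\label{final}

Proposition~\ref{analytic} can be iterated forever, and so it already yields an island tree for every map in $\cU_\delta$. We now extend it to maps of finite smoothness. For an integer $r\ge5$ and $\eps>0$, let $\cV$ be the set of maps $F\circ\Phi$, where $F\in\cU_\delta$ and $\Phi:Q\to\R^2$ is area-preserving with $\|\Phi-\id\|_{C^r}\le\eps$.

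\begin{prop}\label{smooth}
There are $r$, $\eps$, $L$ and a finite set of pairs $(\Psi,q)$, $2\le q\le L$, with the following property. For every $\tilde F\in\cV$, property $(*)$ holds, and there are two pairs in the set such that:
\begin{itemize}
\item[$i)$] $\Psi^{-1}\circ\tilde F^q\circ\Psi\in\cV$;
\item[$ii)$] the sets $\tilde F^j\Psi(Q)$, $0\le j<q$, taken for both pairs, lie in $D_*$ and are at mutual distances at least $1/L$;
\item[$iii)$] the embeddings $\tilde F^j\circ\Psi$ of $Q$ have derivatives bounded by $1/2$, and inverse derivatives bounded by $L$.
\end{itemize}
\end{prop}

\begin{proof}
{\it Step 1).} Let $L_0$ bound the periods and the inverse Jacobians of the cycles in Proposition~\ref{analytic}. Fix $r\ge5$ with $2^r>L_0^2$. We will choose $n$ large and then $\eps$ small. Constants $C_r$ do not depend on $n$ or $\eps$.

Let $\tilde F=F\circ\Phi\in\cV$. Apply Proposition~\ref{analytic} $n$ times, starting from $F$, and compose the charts. We keep two composite charts which differ at the first step. Let $\Psi$ be one of them, with period $q\le L_0^n$. Each map $\varphi_j=F^j\circ\Psi$, $0\le j<q$, is a composition of $n$ holomorphic maps $B\to\frac12B$. By the Schwarz--Pick lemma, $\varphi_j(B)$ has diameter $O(2^{-n})$. The Jacobian of $\varphi_j$ is a constant of modulus at least $L_0^{-n}$. Therefore, on the square $Q'=[-\frac52,\frac52]^2$,
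\begin{equation}\label{phi}
\|D\varphi_j\|_{C^r}\le C_r2^{-n},\qquad \|(D\varphi_j)^{-1}\|_{C^r}\le C_rL_0^n.
\end{equation}

\smallskip
\noindent{\it Step 2).} The generating function of $\Phi$ is of class $C^{r+1}$. Replace it by its Taylor polynomial of degree $r$ at the point corresponding to $\varphi_j(0)$. This polynomial generates a real symplectic map $\Phi_j$ which is $C_r\eps$-close to the identity on $B$. The map $e_j=\Phi_j^{-1}\circ\Phi$ satisfies $\|e_j-\id\|_{C^r}\le C_r\eps$, and it has the same $(r-1)$-jet as the identity at $\varphi_j(0)$. Define
$$\hat\varphi_0=\Psi,\qquad \hat\varphi_{j+1}=F\circ\Phi_j\circ\hat\varphi_j,\qquad g_j=\hat\varphi_j^{-1}\circ e_j\circ\hat\varphi_j.$$
By induction, $\tilde F^j\circ\Psi=\hat\varphi_j\circ g_{j-1}\circ\dots\circ g_0$. Hence
$$\Psi^{-1}\circ\tilde F^q\circ\Psi=\hat F\circ\hat\Phi,\qquad \hat F=\Psi^{-1}\circ\hat\varphi_q,\qquad \hat\Phi=g_{q-1}\circ\dots\circ g_0.$$

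For fixed $n$, the maps $\hat\varphi_j$ are holomorphic and tend to $\varphi_j$ on $B$ as $\eps\to0$. So for small $\eps$ they satisfy (\ref{phi}). Also $\hat F\in\cU_\delta$, because $R_\Psi F\in\cU_{\delta/2}$.

On $\hat\varphi_j(Q')$, the derivatives of $e_j-\id$ of order $i\le r$ are at most $C_r\eps2^{-n(r-i)}$. By the chain rule and (\ref{phi}),
$$\|(e_j-\id)\circ\hat\varphi_j\|_{C^r}\le C_r2^{-nr}\eps.$$
Since $\hat\varphi_j^{-1}$ is analytic, it follows that $\|g_j-\id\|_{C^r(Q')}\le C_rL_0^n2^{-nr}\eps$ for small $\eps$. There are at most $L_0^n$ factors, so
$$\|\hat\Phi-\id\|_{C^r(Q)}\le C_r\,(L_0^22^{-r})^n\,\eps.$$
This is less than $\eps$ if $n$ is large, which proves $i)$. For small $\eps$ the maps $\tilde F^j\circ\Psi$ are $C^1$-close to $\varphi_j$. So $ii)$ and $iii)$ follow from Proposition~\ref{analytic} and (\ref{phi}).
\end{proof}

\noindent{\it Proof of Main Theorem.} The set $\cV$ contains a $C^r$-neighborhood of $H|_Q$, since we may take $F=H$ in its definition. Let $\cN$ be an open neighborhood contained in $\cV$.

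Let $F$ be captured, $f=F^q$, and $f_\emptyset=\Psi_\emptyset^{-1}\circ f\circ\Psi_\emptyset$. Suppose that $\Psi_w$, $q_w$ and $f_w\in\cV$ have been defined. Let $(\Psi^{(i)},q^{(i)})$, $i=0,1$, be the pairs given by Proposition~\ref{smooth} for $f_w$. Set
$$\Psi_{wi}=\Psi_w\circ\Psi^{(i)},\qquad q_{wi}=q_wq^{(i)},\qquad f_{wi}=(\Psi^{(i)})^{-1}\circ f_w^{q^{(i)}}\circ\Psi^{(i)}\in\cV,$$
and $D_w=\Psi_w(D(f_w))$. Part $ii)$ of the theorem holds by construction.

Properties $a)$ and $b)$ of Definition~\ref{tree} follow by induction from $(*)$ and Proposition~\ref{smooth}$\,ii)$. For $|w|=n$ and $0\le j<q_w$, the map $\Psi_\emptyset^{-1}\circ f^j\circ\Psi_w$ is a composition of $n$ of the embeddings in Proposition~\ref{smooth}$\,iii)$. Their upper bound gives $d)$. Their lower bound gives $c)$, since $D(f_w)$ contains a fixed neighborhood of $D_*$. This proves $i)$.

Being captured is clearly a $C^r$-open condition. By Theorem~\ref{univ}, a $C^\infty$-generic map with an elliptic periodic point is captured. Smooth area-preserving diffeomorphisms are dense among those of class $C^{r'}$ \cite{Ze2}, and elliptic periodic points persist. This proves $iii)$.

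Finally, let $F$ be one of the maps in Lemma~\ref{entry}. By Proposition~\ref{back} and Lemma~\ref{transfer}, it has renormalizations arbitrarily close to $H$ on $B$. By Cauchy estimates they lie in $\cN$. This proves $iv)$. \qed

\bigskip

\noindent{\it Proof of Corollary~\ref{cor}.} $i)$ For an infinite word $\omega$, let $\omega|n$ be its first $n$ letters, and put
$$\cC_\omega=\bigcap_n\bigcup_jf^j(D_{\omega|n}).$$
By Definition~\ref{tree} this is a Cantor set on which $f$ is the adding machine with periods $q_{\omega|n}$. It is Lyapunov stable, because the unions are invariant neighborhoods that shrink to it. Different words give disjoint sets.

Let $z_\omega$ be the point $\bigcap_nD_{\omega|n}$. If $\omega$ and $\omega'$ first differ in the $n$-th letter, then $z_\omega$ and $z_{\omega'}$ are at distance at least $C^{-1}L^{-n}$. The mass distribution principle, applied to the image of the uniform Bernoulli measure, shows that these points form a set of dimension at least $\log2/\log L$.

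$ii)$ The $2^n$ disks $D_w$ with $|w|=n$ are disjoint and have area at least $cL^{-2n}$. Their elliptic points lie on distinct orbits of $f$, hence on at least $2^n/q$ distinct orbits of $F$. Take the largest $n$ with $cL^{-2n}\ge\eps$.

$iii)$ The maps in $\cV$ are uniformly bounded in $C^2$, and the scalings form a finite set. So there is a universal $L_1$ with the following property. If a map is $\eps'$-close in $C^1$ to an element of $\cV$, and $\eps'\le1/L_1$, then:
\begin{itemize}
\item it has a fixed point with non-real multipliers, close to the one in $(*)$;
\item its pieces for the two pairs of Proposition~\ref{smooth} are disjoint;
\item its two renormalizations are $L_1\eps'$-close in $C^1$ to those of the given element.
\end{itemize}
If $\eps\le cL_1^{-n}$, we can apply this $n+1$ times, starting from $\Psi_\emptyset^{-1}\circ G^q\circ\Psi_\emptyset$. We obtain $2^n$ distinct periodic orbits of $G^q$ with non-real multipliers. The product of the two multipliers is less than $1$, so each of these orbits is attracting.

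All three statements hold with $\gamma=\log2/\log\max(L^2,L_1)$. \qed

\end{document}
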